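\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb,amsfonts}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\O{{\mathcal O}}
\def\T{{\mathcal T}}
\def\GL{\mathrm{GL}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\exc}{exc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[Linear groups, discriminants, and ranks]
{Linear groups, discriminants, and\\ ranks of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a $g$-dimensional abelian variety without constant part over
the function field of $\P^N_{\C}$, $N\geqslant 2$, and let $D$ be its
reduced discriminant. Suppose that $A$ is semistable or that $D$ is
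irreducible. We prove that the Mordell--Weil rank of $A$ is at most
$C(g)\,m$, where $m$ is the largest multiplicity of $D$ in codimension
two. The degree of $D$ does not enter. More generally, such a bound holds
over every smooth projective variety of dimension at least two for simple
abelian varieties with primitive monodromy and uniformly big
discriminant. The same method bounds the multiplicity of an irreducible
module in the first cohomology of a Galois cover.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $G\subset\GL(V)$ be a finite irreducible linear group and let
$\Lambda$ be a $G$-invariant lattice in $V$ of maximal rank. Popov and
Zarhin \cite{PZ} described the torus $V/\Lambda$ and showed that it is
usually isogenous to a power of an elliptic curve. In that case, twisting
it by a $G$-cover $Y\to X$ gives an abelian variety over $K=\C(X)$, whose
rank counts the copies of $V/\Lambda$ in the Albanese variety of $Y$. How
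many copies can there be? This is the finite monodromy case of the
problem of bounding the rank of an abelian variety $A$ over $K$.

If $X$ is a curve, the Grothendieck--Ogg--Shafarevich formula bounds the
rank linearly in the number of bad fibres \cite{Ray}. Whether there is a
bound independent of this number is unknown even for elliptic curves over
$\C(t)$; see \cite{R76}. If $\dim X\geqslant 2$, restriction to a curve
gives a bound linear in the degree $d$ of the reduced discriminant $D$.
The general estimates that we know in the literature are of the same
order. For $y^2=x^3+f$, where $f=0$ is an irreducible plane curve with
nodes and cusps, Cogolludo-Agust\'\i n and Libgober \cite{CL} identified
the rank with the degree of the Alexander polynomial and bounded it by
$\frac53d-2$. Kloosterman \cite{Kl} improved the constant, and Libgober
\cite{Li} treated isotrivial abelian varieties split by cyclic covers.
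The recent bounds of \cite{GMPSW} for elliptic fibrations are linear in
the degree of the Hodge bundle.

We show that for $\dim X\geqslant 2$ the global invariant $d$ can be
replaced by a local one, the largest multiplicity $m(D)$ of $D$ in
codimension two:
\begin{equation}\label{main}
\rk A(K)\leqslant C\, m(D).
\end{equation}
On $\P^N$ this holds, with $C$ depending only on $\dim A$, for all $A$
without constant part that are semistable or have irreducible
discriminant (Corollary~\ref{proj}). For instance, among semistable
families of $g$-dimensional Jacobians over the plane whose discriminant
has only nodes and cusps, the rank is bounded in terms of $g$. On an
arbitrary $X$, inequality \eqref{main} holds for simple $A$ with
primitive monodromy, provided the class of $D$ stays away from the
boundary of the big cone (Theorem~\ref{abelian}). Theorem~\ref{finite} is
the corresponding statement for finite linear groups. There the linear
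dependence on $m(D)$ is sharp, and neither hypothesis can be dropped
(Examples~\ref{pencil} and \ref{sym}). We do not obtain \eqref{main} for
all abelian varieties; already for abelian surfaces over the plane, this
would imply that ranks over $\C(t)$ are bounded (Example~\ref{weil}).

Both theorems follow from Theorem~\ref{core}, whose proof has three
steps. First, if the rank $r$ is large, the periods of $A$ satisfy a
partial differential equation whose characteristic variety has degree
$O(d/r)$. Consequently, on a cover of bounded degree, a fixed proportion
of $D$ is tangent to one foliation of degree $O(d/r)$. Second, this part
of $D$ is a big divisor. Third, the Bogomolov--Sommese theorem forbids
this unless $r=O(m(D))$. The second step is the main point. It is what
allows arbitrary monodromy groups, and local monodromies with large fixed
spaces such as transvections.

Several ingredients are classical. Applying operators that kill the
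periods to logarithms of points is Manin's idea \cite{Ma}. The
restriction argument in Lemma~\ref{window} is in the spirit of Green
\cite{Gr}. The separation of one foliation from the others in
Lemma~\ref{gap} is a finite-order substitute for microlocalization
\cite{SKK}. The last step is a bound of the kind sought in the Poincar\'e
problem, cf.\ \cite{CLN}, \cite{Ca}.

\vskip 2mm
{\it Notation and terminology.}

$X$ is a smooth complex projective variety of dimension $N\geqslant2$
with a very ample divisor $H$, and $K=\C(X)$.

$D$ is a nonzero reduced divisor on $X$. We put $U=X\setminus D$ and
$d=D\cdot H^{N-1}$.

$m(D)\geqslant1$ is the largest multiplicity of $D$ along a subvariety of
codimension two in~$X$.

For $0<\varepsilon\leqslant1$, we call $D$ {\it $\varepsilon$-big} if
$D-\varepsilon dH$ is pseudo-effective. If $X$ has Picard number one,
every $D$ is $\varepsilon$-big with $\varepsilon=1/H^N$.

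An irreducible representation is {\it primitive} if it is not induced
from a proper subgroup of finite index. For an irreducible local system
$V$ on $U$ we consider the condition
\begin{itemize}
\item[(P)] $V$ is primitive, or $X$ is simply connected and $D$ is
irreducible.
\end{itemize}

The letter $C$ denotes positive constants, not always the same. In
Sections 2 and 3, where $X$ is a surface, they depend only on
$\varepsilon$, on an integer $n$, and on $H^2$ and $K_X\cdot H$.

\section{\bf Some generalities}

In this section and the next one, $X$ is a surface. Fix a finite linear
projection $\varphi\colon X\to\P^2$ given by $H$. For every effective
divisor $Z$ on $X$,
\begin{equation}\label{dom}
Z\leqslant \varphi^*\varphi_*Z\in|(Z\cdot H)H|.
\end{equation}

\begin{dfn}\label{datum}
A {\it period datum of type} $(n,r)$ consists of complex local systems
$V\subset W$ on $U$, a nonzero vector bundle $F$ on $X$, and a map of
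sheaves $W\to F^\vee|_U$ into the holomorphic sections, written as a
pairing $\langle f,w\rangle$, such that:
\begin{itemize}
\item[(D1)] $V$ is irreducible of rank $\leqslant n$, and its monodromy
around every component of $D$ is quasi-unipotent and nontrivial;
\item[(D2)] $W/V$ is constant of rank $r$, and every nonzero local
subsystem of $W$ contains~$V$;
\item[(D3)] no nonzero local section of $F$ is orthogonal to $V$; in
particular, $\rk F\leqslant n$;
\item[(D4)] near all but finitely many points of $D=\{t=0\}$, the
branches of $V$ are $O(|t|^{-1})$ in sectors as sections of $F^\vee$,
and every branch of $W$ is the sum of a branch of $V$ and a section of
$F^\vee$ holomorphic across $D$.
\end{itemize}
\end{dfn}

In the applications, $V$ consists of periods, $W$ of logarithms of
points, and $F$ of invariant differentials. By (D2), the fibre of $W/V$
embeds in $H^1(U,V)$. For a general curve in $|H|$, the fundamental group
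of its intersection with $U$ maps onto $\pi_1(U)$. Hence
\begin{equation}\label{trivial}
r\leqslant Cd.
\end{equation}

Let $x,y\in K$ be the pullbacks of affine coordinates on $\P^2$, let
$H_\infty$ be the pullback of the line at infinity, and let $R$ be the
ramification divisor of $\varphi$. By a {\it cover} $(\pi,B)$ we mean a
divisor $B\in|bH|$ with $B\geqslant 2R+2H_\infty$, together with a finite
Galois morphism $\pi\colon X'\to X$ from a normal surface that is \'etale
outside $B$. By \eqref{dom}, there is a cover $(\mathrm{id},B_0)$ with
$b\leqslant C$.

Put $K'=\C(X')$. We consider coherent sheaves on $X'$ up to finite sets
of points. For such a sheaf $S$, we write $S^\circ$ for its generic stalk
and $S(eB)$ for $S(e\pi^*B)$. Put
$$
\T=\O_{X'}(-B)\,\partial_x\oplus\O_{X'}(-B)\,\partial_y .
$$
The fields in $\O_X(-B)\partial_x+\O_X(-B)\partial_y$ are regular and
vanish along $B$. Therefore $\T$ consists of regular vector fields on
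$X'$ tangent to $\pi^{-1}(B)$, and it is closed under the bracket.
Outside $\pi^{-1}(B)$ it is the whole tangent sheaf.

Let $\rho\colon\widetilde X\to X'$ be a resolution and
$\widetilde H=\rho^*\pi^*H$. For a Weil divisor $Z$ on $X'$, let
$\rho^*Z$ be Mumford's pullback \cite{Mu}, i.e., the unique $\Q$-divisor
with direct image $Z$ that is orthogonal to the exceptional curves. This
operation preserves effectivity, extends the pullback of Cartier
divisors, and commutes with finite pullbacks. A {\it weight} is an ample
rational class $\xi$ on $\widetilde X$ with $\xi\cdot\widetilde H=1$.
Given a weight, put $\deg Z=\xi\cdot\rho^*Z$. Then $\deg\pi^*B=b$ and, by
\eqref{dom}, $\deg\pi^*D\leqslant d$. Degrees and slopes of sheaves are
defined by means of the first Chern class. The degrees lie in a discrete
subgroup of $\Q$, so every nonzero torsion-free sheaf has a subsheaf of
maximal slope, and such a subsheaf is semistable.

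Fix a period datum. Let $\mathcal W$ and $\mathcal V$ be the $K'$-spaces
of rational sections of the pullbacks of the regular singular connections
attached to $W^\vee$ and $V^\vee$, see \cite{D1}. There is an exact
sequence
$$
0\longrightarrow K'^{\,r}\longrightarrow\mathcal W\longrightarrow
\mathcal V\longrightarrow0,
$$
and $\pi^*F\subset\mathcal W$ by (D3) and (D4). The {\it periods} of
$u\in\mathcal W$ are the multivalued functions $\langle u,w\rangle$ with
$w$ in $V$. For a coherent subsheaf $S\subset\mathcal W$ put
$$
S^{[0]}=S,\qquad S^{[j+1]}=S^{[j]}+\T S^{[j]},\qquad
F_j=(\pi^*F)^{[j]}.
$$
Taking symbols gives surjections
\begin{equation}\label{symbol}
S(-jB)^{\oplus(j+1)}\simeq\mathrm{Sym}^j\T\otimes S
\longrightarrow S^{[j]}/S^{[j-1]}.
\end{equation}

Let $\Gamma=\{t=0\}$ be a prime divisor on $X'$. Near its general point,
a period $h$ is a series in the monomials $t^\alpha(\log t)^i$,
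$\alpha\in\Q$. Let $\ord_\Gamma h$ be the least $\alpha$ that occurs. Let
$\nu_\Gamma(h)$ be the least $\alpha$ that occurs after the holomorphic
monomials $1,t,t^2,\ldots$ are discarded; it is $\infty$ if $h$ is
holomorphic. Thus
\begin{equation}\label{nu}
\min(\nu_\Gamma(h),0)\leqslant\ord_\Gamma h\leqslant\nu_\Gamma(h).
\end{equation}
Termwise differentiation gives the following rules for operators regular
along $\Gamma$. An operator of order $c$ lowers $\nu_\Gamma$ by at most
$c$. It lowers $\nu_\Gamma$ by exactly $c$ if its symbol does not vanish
on the conormal bundle of $\Gamma$. A vector field tangent to $\Gamma$
does not lower $\nu_\Gamma$. For an element or a coherent subsheaf of
$\mathcal W$, we define $\ord_\Gamma$ and $\nu_\Gamma$ as the minimum
over all its periods.

\begin{lem}\label{upper}
Let $S\subset F_j$ be a subsheaf such that the image of $S^\circ$ in
$\mathcal V$ is stable under $\partial_x$ and $\partial_y$. If
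$\ord_\Gamma S\geqslant-e_\Gamma$ for all $\Gamma$, where
$\sum e_\Gamma\Gamma$ is an effective divisor, then
$$\textstyle
\deg S\leqslant n\sum e_\Gamma\deg\Gamma .
$$
In particular, $\deg S\leqslant n(j+1)d$.
\end{lem}

\begin{proof}
A local section of $F_j$ is obtained from sections of $\pi^*F$ by regular
differential operators. If it is orthogonal to $V$, then by (D4) its
values on $W$ are holomorphic. Hence $S\cap K'^{\,r}\subset\O_{X'}^r$,
and this sheaf has degree $\leqslant0$.

Let $\overline S$ be the image of $S$ in $\mathcal V$, and let
$u_1,\ldots,u_l$ be a basis of $\overline S{}^\circ$. Let
$w_1,\ldots,w_l$ be a basis of $V$ modulo the annihilator of
$\overline S{}^\circ$, and put $\Phi=\det\langle u_i,w_{i'}\rangle$. Then
$d\Phi/\Phi$ is a closed rational form, so its residue divisor on
$\widetilde X$ is numerically trivial. Therefore
$\sum\ord_\Gamma(\Phi)\deg\Gamma=0$. If $u_1\wedge\ldots\wedge u_l$ has
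order $k_\Gamma$ as a section of $\det\overline S$, then
$\ord_\Gamma\Phi\geqslant k_\Gamma-le_\Gamma$. Hence
$\deg\overline S\leqslant l\sum e_\Gamma\deg\Gamma$. Finally, by (D4) one
may take $\sum e_\Gamma\Gamma=(j+1)\pi^*D$.
\end{proof}

Since $\dim\mathcal V\leqslant n$, the stability assumption holds for
every sheaf of the form $S^{[i]}$ with $i\geqslant n$.

\begin{lem}\label{growth}
Let $S\subset\mathcal W$ be a coherent subsheaf not contained in
$K'^{\,r}$.
\begin{itemize}
\item[(i)] If $\rk S^{[j]}<r/\deg\pi$, then $\rk S^{[j+1]}>\rk S^{[j]}$.
\item[(ii)] Suppose that $X'=X$, or that {\rm(P)} holds and $D$ is not
contained in $B$. Let $\Gamma$ lie over $D$ but not over $B$. Then
$\nu_\Gamma(S^{[j]})=\nu_\Gamma(S)-j<\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Pi=\pi_1(U\setminus B)$, and let $\Pi'$ be its normal subgroup
corresponding to $\pi$. The branches of $W$ orthogonal to $S$ form a
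$\Pi'$-submodule $W_1$ that does not contain $V$.

(i) The ranks of $S^{[j]}$ increase strictly until they reach
$\dim W/W_1$. The intersection of the conjugates of $W_1$, of which there
are at most $\deg\pi$, is zero by (D2). Hence
$\dim W/W_1\geqslant r/\deg\pi$.

(ii) The $\Pi'$-module $V$ is semisimple and isotypic. For primitive $V$
this is Clifford's theorem. If $X$ is simply connected and $D$ is
irreducible, then $\Pi$ is normally generated by the meridians of $D$,
which lie in $\Pi'$, and those of $B$, which act trivially. So $\Pi'$ and
$\Pi$ have the same image in $\GL(V)$. In all cases the meridian of
$\Gamma$ acts nontrivially on $V/(V\cap W_1)$. Thus some period of $S$ is
not holomorphic along $\Gamma$, and the rules above apply.
\end{proof}

\section{\bf The main estimate}

The following theorem is the source of all our bounds.

\begin{thm}\label{core}
Suppose that for every nef class $\xi$ on $X$ with $\xi\cdot H=1$ there
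is a period datum of type $(n,r)$ that satisfies {\rm(P)} and
$c_1(F)\cdot\xi\geqslant\varepsilon d$. Then $r\leqslant C\,m(D)$.
\end{thm}

We keep these assumptions throughout the section. Since
$m(D)\geqslant1$, we may assume that $r$ exceeds any prescribed constant
$C$. The direct image on $X$ of a weight is nef. So for every cover and
every weight we may, and do, choose a datum with
$\deg\pi^*F\geqslant\varepsilon d$. Put
$$
c_0=\lceil4n^2/\varepsilon\rceil,\qquad \gamma=3c_0 .
$$
We first find a long range in which the sheaves of derivatives are almost
semistable and grow linearly.

\begin{lem}\label{window}
Let $L\geqslant2$ be an integer and let $\eta>0$. For all $\theta>0$ that
are small enough in terms of $n,\varepsilon,L,\eta$, the following holds.
Suppose that a cover, a weight, and an integer $k$ are given with
\begin{equation}\label{k}
1/\theta\leqslant k\leqslant\theta r/\deg\pi,\qquad kb\leqslant\theta d.
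\end{equation}
Then there are a number $\mu\geqslant\varepsilon d/2n$, integers $q,p$
with $\max(\gamma,\theta k)\leqslant q\leqslant p/3$ and
$Lp\leqslant k$, and a subsheaf $S\subset F_q$ not contained in
$K'^{\,r}$, with the properties below. Here $M_j=S^{[j-q]}\subset F_j$,
$M_{q-1}=0$, $E_j=M_j/M_{j-1}$, and $\exc=\deg-\mu\rk$.
\begin{itemize}
\item[(i)] Every quotient of $E_j$, $q\leqslant j\leqslant Lp$, has
$\exc\geqslant0$, and $\sum_{j=q}^{Lp}\exc E_j\leqslant\eta pd$.
\item[(ii)] For $p\leqslant j\leqslant Lp$, the sheaves $E_j$ have the
same rank $c$, and $1\leqslant c\leqslant\gamma$.
\item[(iii)] For some $\tau\in\C$, the field
$\ell=\partial_y+\tau\partial_x$ induces isomorphisms
$E_j^\circ\to E_{j+1}^\circ$ for $p\leqslant j<Lp$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mu_j$ be the maximal slope of a subsheaf of $F_j$. This sequence is
nondecreasing, and $\mu_0\geqslant\varepsilon d/n\geqslant2kb$. Let
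$j\leqslant k$ and let $S\subset F_j$ have slope $\mu_j$. Since
$\mu_j>0$ and $F_j\cap K'^{\,r}\subset\O_{X'}^r$, the sheaf $S$ is not
contained in $K'^{\,r}$. So $\rk S^{[k]}\geqslant k+1$ by
Lemma~\ref{growth}. Now \eqref{symbol} and Lemma~\ref{upper} give
$$
(k+1)(\mu_j-kb)\leqslant\deg S^{[k]}\leqslant n(2k+1)d,
$$
whence $\mu_j\leqslant3nd$.

Put $a=3L^\gamma$ and fix an integer $l\geqslant6nc_0L/\eta$. Among the
numbers $q=a^i\lfloor k/a^l\rfloor$, $0\leqslant i<l$, there is one with
$\mu_{aq}-\mu_q\leqslant3nd/l$. For small $\theta$ we have
$q\geqslant\max(\gamma,\theta k)$. Take $S\subset F_q$ of slope $\mu_q$
and put $\mu=\mu_q-kb$. By \eqref{symbol}, all quotients of $E_j$,
$j\leqslant k$, have $\exc\geqslant0$. By Lemma~\ref{upper},
$$
\rk M_j\leqslant n(j+1)d/\mu\leqslant c_0j
\qquad(q+n\leqslant j\leqslant k).
$$
For small $\theta$, Lemma~\ref{growth} now shows that
$\rk E_j\geqslant1$ for $q\leqslant j\leqslant k$. Moreover,
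$\rk E_j\leqslant\gamma$ for some $j$ with $2q<j\leqslant3q$.

For this $j$, take $j-q+1$ distinct values of $\tau$. A binary form of
degree $j-q$ can be prescribed arbitrarily modulo $j-q+1$ nonproportional
linear forms. Hence, by \eqref{symbol}, $E_j^\circ$ maps onto the direct
sum of the spaces $E_j^\circ/(\partial_y+\tau\partial_x)E_{j-1}^\circ$.
Since $j-q+1>\gamma$, one of them is zero. The corresponding field $\ell$
maps $E_{i-1}^\circ$ onto $E_i^\circ$ for all $i\geqslant j$. So from
$3q$ to $k$ the ranks of $E_i$ do not increase and lie in $[1,\gamma]$.
They are therefore constant on $[p,Lp]$ for one of the numbers
$p=3qL^i$, $0\leqslant i<\gamma$. This gives (ii) and (iii). Finally,
$Lp\leqslant aq\leqslant k$, and for small $\theta$
$$
\exc M_{Lp}\leqslant(\mu_{aq}-\mu)\rk M_{Lp}
\leqslant(3n/l+\theta)\,d\,c_0Lp\leqslant\eta pd.
$$
This proves (i).
\end{proof}

Property (i) will be used through the following remark. If all quotients
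of a sheaf have $\exc\geqslant0$, then the $\exc$ of any subsheaf, and in
particular the degree of the torsion subsheaf, is at most the $\exc$ of
the whole sheaf.

Given a cover and a rational vector field $v$ on $X'$, let $D_v$ be the
sum of the prime divisors that lie over $D$, do not lie over $B$, and are
tangent to $v$.

\begin{lem}\label{web}
There are a cover with $\deg\pi\leqslant C$ and $b\leqslant Cd/r$ and,
after a linear change of $x,y$, a field
$v=\partial_x-\lambda\partial_y$ with $\lambda\in H^0(\O_{X'}(B))$ such
that
\begin{equation}\label{start}
\frac{\widetilde H\cdot\rho^*D_v}{\widetilde H^2}\geqslant
\frac{d}{2\gamma H^2}.
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{window} to $(\mathrm{id},B_0)$ and $\xi=H/H^2$, with
$L=3$ and $\eta=1/(4H^2)$. By \eqref{trivial}, we can satisfy \eqref{k}
with $k\geqslant r/C$; then $p\geqslant r/C$. Replacing $x$ by
$x-\tau y$, we assume that $\ell=\partial_y$. Choose $i$ with
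$2p<i\leqslant3p$ and $\exc E_i\leqslant\eta d$.

Let $\overline E_j$ be $E_j$ modulo torsion, and let $Z_j$ be the zero
divisor of the determinant of
$\partial_y\colon\overline E_j(-B_0)\to\overline E_{j+1}$. Then
$$\textstyle
\sum_{j=p}^{i-1}(\deg Z_j-c\deg B_0)
=\exc\overline E_i-\exc\overline E_p\leqslant\eta d .
$$
By this and \eqref{trivial}, one of these divisors, say $Z$, has degree
$\leqslant Cd/r$.

Since $\partial_x$ and $\partial_y$ commute, the endomorphisms
$\partial_y^{-1}\partial_x$ of the spaces $E_j^\circ$,
$p\leqslant j<3p$, are conjugate. Let $T^c+a_1T^{c-1}+\ldots+a_c$ be
their characteristic polynomial. It equals
$\det(T\partial_y-\partial_x)/\det\partial_y$, so its coefficients are
sections of $\O_X(Z)$. By the Cayley--Hamilton theorem, the operator
$$
Q=\partial_x^c+a_1\partial_x^{c-1}\partial_y+\ldots+a_c\partial_y^c
$$
maps $M_{i-c}^\circ$ into $M_{i-1}^\circ$.

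Let $\Gamma$ be a component of $D$, not contained in $B_0+Z$, on whose
conormal bundle the symbol of $Q$ does not vanish. Take a section $u$ of
$M_{i-c}$ at the generic point of $\Gamma$ with the least $\nu_\Gamma$.
By Lemma~\ref{growth}(ii), $\nu_\Gamma(Qu)<\nu_\Gamma(M_{i-1})$. Hence
$Qu$ defines a nonzero torsion element of $E_i$ at $\Gamma$. So the total
degree of such $\Gamma$ is at most $\eta d=\frac14\deg D$.

Let $X'$ be the normalization of $X$ in the splitting field of the
characteristic polynomial, and let $\lambda_1,\ldots,\lambda_c$ be the
roots. Their poles are bounded by $\pi^*Z$. The product of the nonzero
differences $\lambda_j-\lambda_{j'}$ is thus a section of $\O_X(c^2Z)$,
and $\pi$ is \'etale outside $Z$ and the zeros of this section. By
\eqref{dom}, we obtain a cover with $B\geqslant B_0+Z$ and
$b\leqslant Cd/r$. As $r$ is large, $b\leqslant\frac14\deg D$. The symbol
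of $Q$ is the product of the symbols of the fields
$\partial_x-\lambda_j\partial_y$, and it vanishes on the conormal bundles
of components of $D$ outside $B$ of total degree at least
$\frac12\deg D=d/(2H^2)$. One of these fields satisfies \eqref{start}.
\end{proof}

Fix this cover and this field $v$. Choose $\rho$ so that the exceptional
curves and the strict transform of $D_v$ form a simple normal crossing
divisor $\Delta$. Put
$$
\kappa=\min\Bigl(\frac{\varepsilon}{32n^2},\ \frac1{2\gamma H^2}\Bigr).
$$

\begin{lem}\label{gap}
For every weight, either $\deg D_v\leqslant\kappa d/2$ or
$\deg D_v\geqslant\kappa d$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{window} to our cover and the given weight, with
$$
s=\lceil20n^2/\varepsilon\rceil+1,\quad L=(\gamma+2)s,\quad
\eta=\kappa/4,\quad \theta\leqslant\eta/(2\gamma s),\quad
k=\lceil1/\theta\rceil .
$$
Conditions \eqref{k} hold because $r$ is large. Since $v$ is a section of
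$\T(2B)$ and $\T$ is tangent to $\pi^{-1}(B)$, we have
\begin{equation}\label{poles}
v^iM_j\subset M_{j+i}(2iB).
\end{equation}
Use $\ell$ to identify the spaces $E_j^\circ$, $p\leqslant j\leqslant
Lp$, with a single space $E$. Then the symbol of $v$ acts as one and the
same endomorphism of $E$. Write $E=E'\oplus E''$, where this endomorphism
is nilpotent on $E'$ and invertible on $E''$.

Suppose first that $E'=0$. Choose $j$ with $p<j\leqslant2p$ and
$\exc E_j\leqslant\eta d$. The cokernel of
$v\colon E_{j-1}(-2B)\to E_j$ is a torsion sheaf of degree at most
$\eta d+2cb\leqslant2\eta d$. It is nonzero at every component $\Gamma$
of $D_v$, because $v$ does not lower $\nu_\Gamma$, while
$\nu_\Gamma(M_j)<\nu_\Gamma(M_{j-1})$ by Lemma~\ref{growth}(ii). Hence
$\deg D_v\leqslant\kappa d/2$.

Suppose now that $E'\neq0$. Put $j=sp$ and $J=c(j-p)$. We shall construct
a subsheaf of $M_j$ of large degree whose periods have large poles only
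along $D_v$ and $\pi^{-1}(B)$. For $J\leqslant i\leqslant J+j-p$ put
$$
P_i=\{u\in M_j^\circ\mid v^iu\in M_{p+i}^\circ\}.
$$
These are increasing $\C$-subspaces containing $M_p^\circ$. Note that
$j+i\leqslant Lp$.

Let $p<l\leqslant j$. The symbol in $E_l^\circ=E$ of an element of
$P_i\cap M_l^\circ$ lies in $E'$. Conversely, every $e\in E'$ is the
symbol of an element of $P_J\cap M_l^\circ$. To see this, lift $e$ to
$u\in M_l^\circ$. We claim that for $1\leqslant h\leqslant l-p$ one can
change $u$ by terms of lower order so that
$v^{ch}u\in M_{l+ch-h}^\circ$. For $h=1$ this holds already. Suppose it
holds for some $h<l-p$. Subtracting from $u$ an element of
$M_{l-h}^\circ$, we remove the $E''$-component of the symbol of
$v^{ch}u$, and then the claim holds for $h+1$. For $h=l-p$ we obtain
$u\in P_J$.

It follows that all the $P_i$ coincide. By the Leibniz rule,
$K'P_J\subset P_{J+j-p}$. So $P_J$ is a $K'$-subspace, and
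$\mathcal P=M_j\cap P_J$ is a saturated subsheaf of $M_j$ that contains
$M_p$ and has rank at least $j-p$.

We bound $\deg\mathcal P$ from below. Let
$\mathcal N=M_{j+J}/M_{p+J}$, so that $\exc\mathcal N\leqslant\eta pd$.
Filter $M_j/\mathcal P$ and $\mathcal N/\text{torsion}$ by the
saturations of the images of $M_l$ and $M_{l+J}$ respectively. Let
$\mathcal Q_l$ and $\mathcal N_l$, $p<l\leqslant j$, be the graded
pieces. Since $\mathcal Q_l^\circ=E/E'$, inclusion \eqref{poles} shows
that $v^J$ induces $\O_{X'}$-linear injections
$\mathcal Q_l\to\mathcal N_l(2JB)$. The map $E_{l+J}\to\mathcal N_l$ is
generically bijective, so all quotients of $\mathcal N_l$ have
$\exc\geqslant0$. Therefore
$$
\exc(M_j/\mathcal P)\leqslant\exc\mathcal N+2Jb\cdot c(j-p)
\leqslant\eta pd+2kb\cdot\gamma sp\leqslant2\eta pd .
$$
Since $\exc M_j\geqslant0$, we obtain
\begin{equation}\label{low}
\deg\mathcal P\geqslant(s-1)p\,\varepsilon d/2n-2\eta pd .
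\end{equation}

Next we bound the poles of $\mathcal P$. Let $\Gamma$ lie over $D$, but
neither in $D_v$ nor over $B$, and let $t$ be its local equation. Let
$e_\Gamma$ be the length of the torsion of $\mathcal N$ at $\Gamma$; thus
$\sum e_\Gamma\deg\Gamma\leqslant\eta pd$. For a local section $u$ of
$\mathcal P$ we have $t^{e_\Gamma}v^Ju\in M_{p+J}\subset F_{p+J}$, so
$\nu_\Gamma(v^Ju)\geqslant-(p+J+1+e_\Gamma)$. Since $v$ is not tangent to
$\Gamma$, we have $\nu_\Gamma(u)=\nu_\Gamma(v^Ju)+J$. By \eqref{nu},
$$
\ord_\Gamma\mathcal P\geqslant-(p+1+e_\Gamma).
$$
Along all other divisors the poles are bounded by $(j+1)\pi^*D$. As
$M_p\subset\mathcal P\subset M_j$ and $p-q\geqslant n$,
Lemma~\ref{upper} applies and yields
$$
\deg\mathcal P\leqslant n\bigl((j+1)(\deg D_v+b)+(p+1)d+\eta pd\bigr).
$$
Comparing this with \eqref{low} and dividing by $p$, we get
$$
(s-1)\varepsilon d/2n\leqslant2ns(\deg D_v+b)+5nd .
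$$
By the choice of $s$, the term $5nd$ is at most half of the left-hand
side. Hence $\deg D_v+b\geqslant\varepsilon d/16n^2\geqslant2\kappa d$.
Since $b\leqslant\kappa d$, the lemma follows.
\end{proof}

The form $\omega=dy+\lambda\,dx$ annihilates $v$. Let $(\omega)$ be its
divisor as a rational section of $\Omega^1_{\widetilde X}(\log\Delta)$.
The singularities of $D$ enter only through the next lemma.

\begin{lem}\label{local}
$(\omega)+2\rho^*\pi^*B\geqslant\rho^*D_v/m(D)$.
\end{lem}

\begin{proof}
Work near a point $P'\in X'$ over $P\in X$. Multiplying $\omega$ by the
square of a local equation of $B$, we obtain a form
$\omega'=a_1dt_1+a_2dt_2$, where $t_1,t_2$ are coordinates at $P$ and
$a_1,a_2$ are regular at $P'$. We must show that along every prime
divisor $\Gamma$ of $\widetilde X$ the order of $\omega'$ is at least
$1/m(D)$ times the coefficient of $\Gamma$ in $\rho^*D_v$. This is clear
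if the coefficient is zero. It is also clear if $\Gamma$ lies in the
strict transform of $D_v$: the restriction of $\omega'$ to $\Gamma$ is
zero, so $\omega'$ vanishes along $\Gamma$ as a logarithmic form.

Let $\rho(\Gamma)=P'\in D_v$. Choose the coordinates so that $t_1=0$ is
not tangent to $D$ at $P$. Then $D$ has an equation
$$\textstyle
\prod_{i=1}^{m}(t_2-\psi_i)=0,\qquad m\leqslant m(D),
$$
where the $\psi_i$ and their derivatives $\psi_i'=d\psi_i/dt_1$ are
convergent power series in $t_1^{1/e}$ for some $e$. Adjoin $t_1^{1/e}$
to the germ $(X',P')$ and take a component $X''$ of the normalization.
Extend $\ord_\Gamma$ to a divisorial valuation $w$ over $X''$. Use the
same letter for the coefficient in Mumford's pullback and for the
logarithmic order of a form, both normalized like $w$. Neither changes
under pullback to $X''$, and $w(dh)\geqslant w(h)$ for every function
$h$.

The pullback of $D_v$ to $X''$ is reduced. Write it as
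$\sum_{i=1}^mD_i$, where $t_2=\psi_i$ on $D_i$, and choose $i$ with
$w(D_i)\geqslant w(D_v)/m$. We have
$$
\omega'=(a_1+a_2\psi_i')\,dt_1+a_2\,d(t_2-\psi_i).
$$
Since $\omega'$ restricts to zero on $D_i$, the regular function
$a_1+a_2\psi_i'$ vanishes on $D_i$, and so does $t_2-\psi_i$. Mumford's
pullback preserves effectivity, so $w$ of each of these functions is at
least $w(D_i)$. Hence $w(\omega')\geqslant w(D_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
The real ample classes $\xi$ on $\widetilde X$ with
$\xi\cdot\widetilde H=1$ form a convex set in which the weights are
dense. By Lemma~\ref{gap}, the function $\xi\cdot\rho^*D_v$ takes no
value in the interval $(\kappa d/2,\kappa d)$ on this set. By
\eqref{start}, its value at the point $\widetilde H/\widetilde H^2$ of
the closure is at least $\kappa d$. Hence it is at least $\kappa d$
everywhere, i.e., $\rho^*D_v-\kappa d\widetilde H$ is pseudo-effective.
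By Lemma~\ref{local}, so is
$$
(\omega)-\bigl(\kappa d/m(D)-2b\bigr)\widetilde H .
$$
By the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV}, an invertible
subsheaf of $\Omega^1_{\widetilde X}(\log\Delta)$ has Iitaka dimension at
most one. So $(\omega)$ is not big. Since $\widetilde H$ is big, we
conclude that $\kappa d/m(D)\leqslant2b\leqslant Cd/r$.
\end{proof}

\section{\bf The case of finite monodromy}

Now let $N\geqslant2$ be arbitrary. If $N>2$, let $X_0$ be the
intersection of $N-2$ very general members of $|H|$. By the theorems of
Bertini and Lefschetz, $D_0=D\cap X_0$ is reduced, $m(D_0)=m(D)$,
$\pi_1(X_0)=\pi_1(X)$, and $\pi_1(X_0\setminus D_0)=\pi_1(U)$. If $D$ is
irreducible or $\varepsilon$-big, then so is $D_0$. The numerical
invariants of $X_0$ depend only on $(X,H)$. We use this to pass to
surfaces in the proofs below. For $X=\P^N$ we have $X_0=\P^2$, so the
constants do not depend on $N$.

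\begin{thm}\label{finite}
Let $G\subset\GL(V)$ be a finite irreducible group and $n=\dim V$. Let
$Y\to X$ be a normal Galois $G$-cover whose branch divisor $D$ is
$\varepsilon$-big, and let $\widetilde Y$ be a smooth projective model of
$Y$. Suppose that $G$ is primitive, or that $X$ is simply connected and
$D$ is irreducible. Then the multiplicity of $V$ in
$H^1(\widetilde Y,\C)$ is at most $C\,m(D)$, where $C$ depends only on
$X,H,n,\varepsilon$.
\end{thm}

\begin{proof}
The space $H^1(\widetilde Y,\C)$ embeds in the cohomology of the preimage
of $U$, so the multiplicity does not decrease on passing to $X_0$. Thus
we assume that $N=2$. Denote the multiplicity by $h$ and the cover by
$\sigma$. The character of $H^1(\widetilde Y,\C)$ is rational, so all
Galois conjugates $V'$ of $V$, including the dual, have multiplicity $h$.
Put $\Omega(V')=(H^0(\widetilde Y,\Omega^1)\otimes V')^G$. By the Hodge
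decomposition,
\begin{equation}\label{hodge}
\dim\Omega(V')+\dim\Omega(\overline{V'})=h .
\end{equation}

Let $\mathcal L=(\sigma_*\O_Y\otimes V')^G$ and $F=\mathcal L^\vee$. Over
$U$, identify $V'$ with the sheaf of locally constant sections of
$\mathcal L$. Given a subspace of $\Omega(V')$ of dimension $r$, let $W$
be the sheaf of holomorphic sections of $\mathcal L|_U$ whose
differential lies in it. This is a period datum of type $(n,r)$. Indeed,
(D1) holds because $G$ acts faithfully, (D2) holds because a nonzero
holomorphic form on $\widetilde Y$ has no single-valued primitive, and
(D3) is clear. Near a general point of a component $\Gamma=\{t=0\}$ of
$D$, the bundle $\mathcal L$ has a basis $t^{\alpha_i}e_i$ with
$0\leqslant\alpha_i<1$. Here the $e_i$ are eigenvectors of a generator of
the inertia group, with eigenvalues $\exp(2\pi\sqrt{-1}\,\alpha_i)$.
Every element of $\Omega(V')$ has a local holomorphic primitive, which
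becomes equivariant after averaging. This gives (D4), and also
$$\textstyle
c_1(F)\equiv\sum_\Gamma\bigl(\sum_i\alpha_i\bigr)\Gamma .
$$

For each $\Gamma$ choose an eigenvalue $\zeta\neq1$ of the inertia
generator on $V$, and let $\zeta'$ be its conjugate on $V'$. For both
$V'$ and $\overline{V'}$, the coefficient of $\Gamma$ is at least
$(1-\mathrm{Re}\,\zeta')/2\pi$. The mean of the primitive roots of unity
of any order $>1$ is at most $1/2$. So, given a nef $\xi$ with
$\xi\cdot H=1$, there is a conjugate $V'$ such that
$$
c_1(F)\cdot\xi\geqslant D\cdot\xi/4\pi\geqslant\varepsilon d/4\pi
$$
for both $V'$ and $\overline{V'}$. By \eqref{hodge}, one of these two
gives a datum of type $(n,\lceil h/2\rceil)$. It remains to apply
Theorem~\ref{core}.
\end{proof}

\begin{cor}
Under the assumptions of Theorem~{\rm\ref{finite}}, let $\Lambda$ be a
$G$-invariant lattice of rank $2n$ in $V$. Then the group of
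$G$-equivariant homomorphisms
$\mathrm{Alb}(\widetilde Y)\to V/\Lambda$ has rank at most $C\,m(D)$.
\end{cor}

\begin{proof}
This group embeds in $\mathrm{Hom}_G(H_1(\widetilde Y,\Z),\Lambda)$, and
$\Lambda\otimes\C\simeq V\oplus\overline V$.
\end{proof}

\begin{ex}\label{pencil}
For a $G$-cover of $\P^1$ with $m$ branch points, the multiplicity of $V$
in $H^1$ is at least $m-2n$. Pull the cover back to $\P^2$ by the
projection from a point. Then $D$ consists of $m$ concurrent lines. Hence
the order of growth in Theorem~\ref{finite} is sharp for every nontrivial
primitive $G$. Pulling back to $\P^1\times\P^1$ instead, we get a smooth
$D$. So the assumption that $D$ is $\varepsilon$-big cannot be dropped.
\end{ex}

\begin{ex}\label{sym}
Let $Y$ be the square of a hyperelliptic curve of genus $h$. The
hyperelliptic involutions and the transposition of the factors generate
the Weyl group $G$ of type $B_2$, and $Y/G=\P^2$. Here $D$ consists of a
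conic and $2h+2$ tangent lines, so $m(D)=2$. The reflection
representation of $G$ is imprimitive and has multiplicity $2h$ in
$H^1(Y,\C)$. So (P) cannot be dropped.
\end{ex}

\section{\bf The case of arbitrary monodromy}

Let $A$ be an abelian variety of dimension $g$ over $K$. Its {\it reduced
discriminant} $D$ is the sum of the prime divisors of $X$ at which $A$
has bad reduction. Then $A$ extends to an abelian scheme over $U$, see
\cite{Gro}, and its $K$-points extend to sections. Let $\mathbf H$ be the
local system of first homology groups. Its monodromy around every
component of $D$ is quasi-unipotent and nontrivial \cite{SGA}.

We recall two results of Deligne. First, $\mathbf H_\Q$ is semisimple,
and its isotypic components come from abelian subvarieties
\cite[Sections 4.2 and 4.4]{D2}. Second, $\mathbf H_\C$ is a direct sum
of complex subvariations of Hodge structure $V_i$ that are irreducible as
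local systems, and an irreducible local system carries at most one
polarizable complex variation up to a shift of the grading
\cite[Proposition 1.13]{D3}. We say that $A$ has {\it primitive
monodromy} if all the $V_i$ are primitive. This is so whenever the
Zariski closure of the monodromy group is connected.

\begin{thm}\label{abelian}
Let $A$ be a simple abelian variety of dimension $g$ over $K$ whose
reduced discriminant $D$ is $\varepsilon$-big. Suppose that $A$ has
primitive monodromy, or that $X$ is simply connected and $D$ is
irreducible. Then
$$
\rk A(K)\leqslant C\,m(D),
$$
where $C$ depends only on $X,H,g,\varepsilon$.
\end{thm}

\begin{proof}
Since $A$ is simple and $D\neq0$, it has no constant part. By the
Lang--N\'eron theorem, $A(K)$ is finitely generated; let $h$ be its rank.
The exponential sequence gives a map $A(K)\to H^1(U,\mathbf H_\Z)$. Its
kernel is divisible, hence zero. As $\mathbf H_\Q$ is isotypic, the $V_i$
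are Galois conjugate local systems, and each of them satisfies (D1). We
use simplicity only through these facts, which persist on $X_0$. So we
assume that $N=2$.

Suppose that the monodromy group $G$ is finite. Then $A$ becomes constant
on a $G$-cover $Y$, and the classes of its points lie in
$(H^1(\widetilde Y,\C)\otimes\mathbf H_\C)^G$. Theorem~\ref{finite} gives
the claim.

Suppose now that it is infinite. Let $I$ be the set of $i$ such that both
Hodge types occur in $V_i$. The other $V_i$ are unitary, so $I$ is not
empty. Let $\sigma\colon Y\to X$ be the normalization of $X$ in
$K(A[3])$. Its degree $e$ is bounded in terms of $g$. Outside a finite
subset of $Y$, the variety $A$ extends to a semi-abelian scheme
\cite{SGA}. The Lie algebra $\mathcal E$ of this scheme is the quotient
of the canonical extension of $\mathbf H\otimes\O$ by the extended Hodge
subbundle. Hence $\mathcal E=\bigoplus\mathcal E_i$. Let $\mathcal L_i$
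be the sheaf of Galois invariants of $\sigma_*\mathcal E_i$, extended to
a vector bundle on $X$, and put $F^{(i)}=\mathcal L_i^\vee$. As in
Section~4, near a general point of $D$ the bundle $\mathcal L_i$ has a
basis $t^{\alpha_l}e_l$ with $0\leqslant\alpha_l<1$ and
$e\alpha_l\in\Z$, where the $e_l$ form a basis of $\mathcal E_i$
consisting of eigenvectors of the inertia group.

We construct the period data. The image of $A(K)\otimes\C$ in
$H^1(U,\mathbf H_\C)$ is defined over $\Q$. Hence its projections to the
cohomology of the isotypic components of $\mathbf H_\C$ all have the same
dimension. There are at most $2g$ summands $V_i$. So each isotypic
component contains a summand for which the projection has dimension at
least $r=\lceil h/2g\rceil$. For $i\in I$, summands isomorphic to $V_i$
are isomorphic to it as variations and give the same bundle $F^{(i)}$.
Thus we may assume that $V_i$ itself is such a summand.

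Choose $r$ points whose classes in $H^1(U,V_i)$ are linearly independent.
Let $W\subset\mathcal L_i|_U$ be spanned by $V_i$ and the $i$-th
components of their logarithms. Then (D2) and (D3) hold. The branches of
$V_i$ have logarithmic growth in $\mathcal E_i$, which gives the first
half of (D4). A multiple of any point extends to the semi-abelian scheme,
so it has a holomorphic logarithm near a general point of
$\sigma^{-1}(D)$. Averaging this logarithm over the inertia group changes
it by a section of $\mathbf H_\Q$ and yields a holomorphic section of
$\bigoplus\mathcal L_i$. This gives the second half. So
$(V_i,W,F^{(i)})$ is a period datum of type $(2g,r)$.

It remains to bound the degrees from below; this is a version of the
known estimate of the conductor by the height, cf.\ \cite{HP}. For
$i\notin I$ the bundle $\mathcal E_i$ is zero or flat. Therefore
\begin{equation}\label{height}
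\sum_{i\in I}c_1(F^{(i)})\equiv\frac1e\,\sigma_*c_1(\mathcal E^\vee)
+\sum_\Gamma a_\Gamma\Gamma ,
\end{equation}
where $a_\Gamma\geqslant0$ is the sum of the exponents $\alpha_l$ over
all $i\in I$.

If the monodromy around a component $\Gamma$ of $D$ has finite order,
then $A$ has good reduction on $Y$ over $\Gamma$. The fibre of
$\bigoplus_{i\in I}V_i$ there is the sum of the fibre of
$\bigoplus_{i\in I}\mathcal E_i$ and its complex conjugate, and inertia
acts on it nontrivially. Hence $a_\Gamma\geqslant1/e$.

Over the other components of $D$ the reduction on $Y$ has a nonzero toric
part. By Zarhin's trick \cite{Za}, $(A\times A^\vee)^4$ has a principal
polarization. There is a weight $k=k(g)$ such that the Siegel cusp forms
of degree $8g$ and weight $k$ have no common zero. A suitable one of them
gives a nonzero section of $(\det\mathcal E^\vee)^{\otimes8k}$ that
vanishes along every divisor with nonzero toric part
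\cite[Chapter V]{FC}.

It follows that the class \eqref{height} minus $D/(8ke)$ is
pseudo-effective. So for every nef $\xi$ with $\xi\cdot H=1$ there is
$i\in I$ with $c_1(F^{(i)})\cdot\xi\geqslant\varepsilon d/(16gke)$.
Theorem~\ref{core} now gives $h\leqslant2gr\leqslant C\,m(D)$.
\end{proof}

\begin{cor}\label{proj}
For every $g$ there is a constant $C(g)$ with the following property. Let
$A$ be a $g$-dimensional abelian variety without constant part over
$K=\C(\P^N)$, $N\geqslant2$, with reduced discriminant $D$. Suppose that
one of the following conditions holds:
\begin{itemize}
\item[(i)] $A$ has primitive monodromy;
\item[(ii)] $A$ has semistable reduction at every prime divisor of
$\P^N$;
\item[(iii)] $D$ is irreducible.
\end{itemize}
Then $\rk A(K)\leqslant C(g)\,m(D)$.
\end{cor}

\begin{proof}
In case (ii) the monodromy group is generated by unipotent elements. Its
Zariski closure is then connected, so (i) holds. Since $\P^N$ is simply
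connected and $A$ has no constant part, every simple factor of $A$ has a
nonzero reduced discriminant. It is contained in $D$ and is $1$-big.
Apply Theorem~\ref{abelian} to each factor.
\end{proof}

\begin{ex}\label{weil}
Let $E$ be a nonconstant elliptic curve over $\C(t)$ with $m$ bad fibres.
Pull it back to $\P^2$ by the projection from a point. Then $m(D)=m$, and
Corollary~\ref{proj} becomes, up to the constant, the
Grothendieck--Ogg--Shafarevich bound for $E$.

Now pull $E$ back to $\P^1\times\P^1$ by the first projection, and let
$A$ be its Weil restriction along the double cover
$\P^1\times\P^1\to\P^2$. This is an abelian surface whose reduced
discriminant consists of a conic and $m$ tangent lines, and
$\rk A(K)\geqslant\rk E(\C(t))$. Since $m(D)=2$, the conclusion of
Corollary~\ref{proj} for all abelian surfaces would imply that the ranks
of nonconstant elliptic curves over $\C(t)$ are bounded.
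\end{ex}

\end{document}
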